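\documentclass{article}
\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Lie}{\mathcal{L}}

\title{A comparison principle and the existence time of Ricci flow\\ with nonnegative isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Pinching cones have determined what the singularities of a Ricci flow with positive isotropic curvature look like. We study when they occur. For nonnegative isotropic curvature in dimension $n\geq7$, and for weakly PIC1 in dimension $n\geq 3$, we show that the linearized flow preserves a convex cone of symmetric two-tensors. This gives a Riemannian counterpart of the Tian--Zhang criterion: if $g-2T\Ric+\Lie_Xg$ lies in the cone for a vector field $X$ of at most linear growth, then the complete metric $g$ starts a complete Ricci flow on $[0,T)$. No upper curvature bound and no lower volume bound are assumed. On compact manifolds we also obtain an Anderson--Chow estimate, a comparison principle, and a formula for the singular time.
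\end{abstract}

\section{Introduction}

\subsection{The positive isotropic curvature condition}

Isotropic curvature goes back to Micallef and Moore \cite{MM}. For an algebraic curvature tensor $R$ on $\mathbb{R}^n$, $n\geq4$, consider the inequality
\begin{equation}\label{eq pic}
R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}\geq 0.
\end{equation}
We call $R$ WPIC if (\ref{eq pic}) holds in all orthonormal four-frames with $\lambda=1$, and WPIC1 if it holds in all orthonormal four-frames with any $\lambda\in[0,1]$. When $n=3$, WPIC1 means $\Ric\geq0$. The corresponding closed convex cones are $C_{PIC}$ and $C_{PIC1}$, and their interiors define PIC and PIC1. Writing $K_{ij}=R_{ijij}$, we have
\begin{equation}\label{eq cycles}
K_{13}+K_{14}+K_{23}+K_{24}\geq0\ \text{ on }C_{PIC},\qquad K_{13}+K_{23}\geq0\ \text{ on }C_{PIC1}.
\end{equation}
We also use the standard bound $|R|\leq c\,\scal$, which holds on $C_{PIC1}$, and on $C_{PIC}$ if $n\geq5$ (see \cite[Remark 2.2]{BN}). Throughout, $c$ is a positive constant depending only on $n$, which may change from line to line.

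\subsection{Basic facts regarding the Ricci flow and its linearization}

Let $\partial_tg=-2\Ric$, and let $D_t$ be the time derivative in an evolving orthonormal frame. Then $(D_t-\Delta)R=Q(R)$ with $Q$ quadratic. The ODE $\frac{\mathrm{d}}{\mathrm{d}t}R=Q(R)$ leaves $C_{PIC}$ and $C_{PIC1}$ invariant \cite{BS,Ng,Ha}. Up to diffeomorphisms, the linearization of the flow is the Lichnerowicz heat equation for a symmetric two-tensor $h$,
\begin{equation}\label{eq lich}
(D_t-\Delta)h=2R\ast h,\qquad (R\ast h)_{ik}=\sum_{p,q}R_{ipkq}h_{pq}.
\end{equation}
If the curvature operator is nonnegative, then (\ref{eq lich}) preserves $h\geq0$; see \cite{CH}. In dimension three, Anderson and Chow \cite{AC} bounded $|h|$ in terms of the scalar curvature. Their estimate is a main ingredient in the uniqueness of Ricci flow through singularities \cite{BK}, and its proof uses three-dimensional algebra.

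\subsection{Some related results on various PIC conditions}

Brendle \cite{Br08} proved that compact PIC1 manifolds shrink to round points. He then constructed pinching cones and a surgery theory for PIC in dimension $n\geq12$ \cite{Br19}. The range was extended to $n\geq9$ by Chen \cite{Chen}, to $n=8$ by Cho \cite{Cho}, and to $n\geq5$ by Brendle and Tsiamis \cite{BT}. So the shape of PIC singularities is now understood in every dimension.

These works do not say how long the flow stays smooth. In K\"ahler geometry that question has a complete answer. By a theorem of Tian and Zhang \cite{TZ}, the flow on a compact manifold exists exactly as long as the linear inequality $\omega-2T\Ric(\omega)+i\partial\bar\partial\varphi>0$ can be solved; see \cite{LZ} for a noncompact version.

For noncompact Riemannian manifolds with unbounded curvature, even short-time existence is a difficult problem. Cabezas-Rivas and Wilking \cite{CW} solved it for nonnegative complex sectional curvature. For WPIC1 it is solved under a uniform lower bound on the volume of unit balls \cite{ST21,Lai,Ho}, building on \cite{BCW} in higher dimensions. Topping \cite{To} conjectures that the volume bound is unnecessary. For recent work on stability under WPIC1 see \cite{CLL}.

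\subsection{Main result}

Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of a symmetric two-tensor. We work in either of the following two settings.
\begin{enumerate}
\item[(I)] $n\geq7$, $C=C_{PIC}$, and $\Gamma$ is the cone of symmetric two-tensors with
\[
\lambda_1+\lambda_2\geq0,\qquad \lambda_n\leq\lambda_1+\dots+\lambda_{n-1},\qquad \lambda_n\leq\tfrac{n-2}{2}\lambda_1+\lambda_2+\dots+\lambda_{n-1}.
\]
\item[(II)] $n\geq3$, $C=C_{PIC1}$, and $\Gamma$ is the cone of symmetric two-tensors with $\lambda_1+\lambda_2\geq0$.
\end{enumerate}

\begin{theorem}\label{thm main}
In setting (I) or (II), let $(M^n,g_0)$ be complete and connected, with curvature in $C$. Let $T>0$ and $p\in M$. Suppose that a smooth vector field $X_0$ satisfies $|X_0|\leq A\,d_{g_0}(p,\cdot)+A_0$ for some constants $A,A_0$, and
\begin{equation}\label{eq criterion}
g_0-2T\Ric_{g_0}+\Lie_{X_0}g_0\in\Gamma\quad\text{at every point.}
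\end{equation}
Then there is a smooth complete Ricci flow $g(t)$, $t\in[0,T)$, with $g(0)=g_0$ and with curvature in $C$.
\end{theorem}

The time $T$ is sharp. On a shrinking soliton with $\Ric+\nabla^2f=\frac{1}{2T}g$, the tensor in (\ref{eq criterion}) vanishes for $X_0=-T\nabla f$. Since $g$ is an interior point of $\Gamma$, the theorem also shows that a bound on $\Ric-\frac12\Lie_{X_0}g$ gives a definite existence time, however large the curvature is.

Our method is to look for an invariant cone for the pair $(R,h)$, instead of a smaller cone for $R$ alone. The algebraic statement is the following.

\begin{theorem}\label{thm cone}
In setting (I) or (II), if $R\in C$ and $h\in\Gamma$, then $R\ast h$ lies in the tangent cone $T_h\Gamma$. Hence $C\times\Gamma$ is invariant under the ODE $\frac{\mathrm{d}}{\mathrm{d}t}(R,h)=(Q(R),2R\ast h)$.
\end{theorem}

The proof of Theorem \ref{thm main} has three steps.
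\begin{enumerate}
\item Evolve $X$ by the heat equation. Then $h=g-2(T-t)\Ric+\Lie_Xg$ solves (\ref{eq lich}), so it should stay in $\Gamma$. Its trace gives $2(T-t)\scal\leq n+2\,\mathrm{div}X$.
\item If $|R|\leq K$, then $|\nabla X|$ is of order $|X|\sqrt K$. So $\sqrt K$ is of order at most $|X|/(T-t)$.
\item Errors caused by a cutoff travel at a speed of order $\sqrt K$. This speed grows at most linearly in space, so the flow can be built on larger and larger balls for a common time.
\end{enumerate}

On compact manifolds, Theorem \ref{thm cone} has three further consequences. Each holds in both settings.

\begin{corollary}[Anderson--Chow estimate]\label{cor AC}
Let $g(t)$, $t\in[0,T)$, be a Ricci flow on a compact manifold with curvature in $C$, and let $h$ solve (\ref{eq lich}). If $h(0)\in\Gamma$, then $h(t)\in\Gamma$ for all $t$. For arbitrary $h(0)$,
\[
|h|(x,t)\leq c\,\big(1+t\,\scal(x,t)\big)\sup_M|h(0)|.
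\]
\end{corollary}

\begin{corollary}[Singular time]\label{cor time}
Let $(M,g_0)$ be compact with curvature in $C$, and suppose that its Ricci flow becomes singular at time $T<\infty$. Then there is a bounded linear functional $L$ on continuous symmetric two-tensors, nonnegative on those with values in $\Gamma$, such that
\[
L(\Lie_Xg_0)=0\ \text{ for all smooth }X,\qquad L(\Ric_{g_0})=1,\qquad L(g_0)=2T.
\]
In setting (II) there is therefore a stationary two-dimensional varifold $V$ in $(M,g_0)$ with
\[
T=\frac{\mathrm{mass}(V)}{\int \tr_P\Ric_{g_0}\,\mathrm{d}V(x,P)}.
\]
\end{corollary}

Here a varifold is a Radon measure on the bundle of two-planes; it need not be rectifiable. It plays the role of the shrinking curve in the K\"ahler--Ricci flow.

\begin{corollary}[Comparison principle]\label{cor comparison}
Let $g_s$, $s\in[0,1]$, be a smooth path of metrics on a compact manifold, with curvature in $C$ and $\partial_sg_s\in\Gamma$. If all the flows $g_s(\cdot)$ are smooth on $[0,t]$, then there is a diffeomorphism $(M,g_1(t))\to(M,g_0(t))$, isotopic to the identity, which does not increase the area of any tangent two-plane. If all $g_s$ are PIC1, then the extinction time is nondecreasing in $s$.

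Such a path exists whenever $g_0\leq g_1$ are conformal to each other and have curvature in $C$.
\end{corollary}

\begin{remark}
Theorem \ref{thm main} gives a sufficient condition for existence. We do not claim that it is necessary, and it does not settle Topping's conjecture. We also make no claim for WPIC in dimensions $4$, $5$ and $6$.
\end{remark}

Several ingredients come from earlier work. Solutions of (\ref{eq lich}) formed from $g$, $\Ric$ and Lie derivatives are familiar from the study of solitons and ancient solutions, for instance \cite{Br20,DSS}. Lemma \ref{lem plane} is the argument used in \cite{Br19,Chen} for the two smallest Ricci eigenvalues. Building a flow by repeated extension on shrinking domains is due to Hochard \cite{Ho} and Simon--Topping \cite{ST21}.

Section 2 collects evolution equations. Section 3 proves Theorem \ref{thm cone} and the three corollaries. Section 4 proves Theorem \ref{thm main}.

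\section{Some formulas related to the Lichnerowicz heat equation}

\begin{lemma}\label{lem commute}
For every time-dependent vector field $X$ along a Ricci flow,
\[
(D_t-\Delta)\nabla_iX_j=\nabla_i\big((D_t-\Delta)X\big)_j+2\sum_{p,q}R_{ipjq}\nabla_pX_q.
\]
Consequently $(D_t-\Delta-2R\,\ast)\Lie_Xg=\Lie_{(D_t-\Delta)X}\,g$.
\end{lemma}

\noindent\textit{Proof.} We sum over repeated indices. The evolution of the connection gives
\[
D_t\nabla_iX_j=\nabla_iD_tX_j+\Ric_{ip}\nabla_pX_j+(\nabla_j\Ric_{iq}-\nabla_q\Ric_{ij})X_q.
\]
The Ricci identity and the second Bianchi identity give
\[
\Delta\nabla_iX_j=\nabla_i\Delta X_j+\Ric_{ip}\nabla_pX_j-2R_{ipjq}\nabla_pX_q+(\nabla_j\Ric_{iq}-\nabla_q\Ric_{ij})X_q.
\]
Subtract, and then symmetrize in $i,j$. $\hfill\square$

\medskip

We call $(g,X)$ a \emph{solution} if $g$ is a Ricci flow and $(D_t-\Delta)X=0$. The Ricci tensor solves (\ref{eq lich}). Since $D_tg=0$ and $R\ast g=\Ric$, so does $g+2t\Ric$. By Lemma \ref{lem commute}, for every solution the tensor
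\begin{equation}\label{eq h}
h=g-2(T-t)\Ric+\Lie_Xg
\end{equation}
solves (\ref{eq lich}). Moreover $(\partial_t-\Delta)|X|\leq0$ where $X\neq0$, and
\begin{equation}\label{eq bochner}
(\partial_t-\Delta)|X|^2=-2|\nabla X|^2,\qquad (\partial_t-\Delta)|\nabla X|^2\leq-2|\nabla^2X|^2+c|R||\nabla X|^2.
\end{equation}

\section{Construction of the invariant cone}

\subsection{The dual cone}

Put $m=\frac{n-2}{2}$. Let $P_{ij}$ be the orthogonal projection onto $\mathrm{span}\{e_i,e_j\}$, and let
\[
E=\diag(1,\dots,1,-1),\qquad F=\diag(m,1,\dots,1,-1),\qquad F'=\diag(-1,1,\dots,1,m).
\]
In setting (I), a \emph{generator} is an $O(n)$-conjugate of $P_{12}$, $E$ or $F$. In setting (II) it is a conjugate of $P_{12}$. In both cases $\Gamma$ is the set of $h$ with $\langle a,h\rangle\geq0$ for all generators $a$. So $\Gamma$ is closed, convex and $O(n)$-invariant.

The generators form a compact set and have positive trace. Hence the dual cone $\Gamma^*$ consists of their finite nonnegative combinations. The identity is an interior point of $\Gamma$. Since $\lambda_1+\lambda_2\geq0$ and $n\geq3$, we have
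\begin{equation}\label{eq pointed}
|h|\leq c\,\tr\,h\quad\text{for }h\in\Gamma.
\end{equation}
In setting (I), one checks from the eigenvalues that $E,F\in\Gamma$.

For fixed $R$, let $\Phi(a,h)=\langle R\ast h,a\rangle$. This bilinear form is symmetric. For diagonal $a$ and $h$,
\begin{equation}\label{eq Phi}
\Phi(a,h)=\sum_{i<j}K_{ij}(a_ih_j+a_jh_i).
\end{equation}

\subsection{Elementary lemmas}

\begin{lemma}\label{lem plane}
Let $R\in C$, and let $h\in\Gamma$ be diagonal with $h_1+h_2=0$. Then $\Phi(P_{12},h)\geq0$.
\end{lemma}

\noindent\textit{Proof.} Put $\beta_i=K_{1i}+K_{2i}$ for $i\geq3$. Then $\Phi(P_{12},h)=\sum_{i\geq3}\beta_ih_i$, and $h_i\geq|h_1|$ for $i\geq3$. If all $\beta_i\geq0$ we are done, and this covers setting (II).

In setting (I), suppose that $\beta_3<0$, say. By (\ref{eq cycles}), $\beta_i\geq|\beta_3|$ for $i\geq4$. Also $h_3\leq\sum_{i\neq3}h_i=\sum_{i\geq4}h_i$. Hence $\Phi(P_{12},h)\geq|\beta_3|\big(\sum_{i\geq4}h_i-h_3\big)\geq0$. $\hfill\square$

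\medskip

The next lemma is the only place where $n\geq7$ is needed.

\begin{lemma}\label{lem F}
If $n\geq7$ and $R\in C_{PIC}$, then $\Phi(F,F')\geq0$.
\end{lemma}

\noindent\textit{Proof.} Let $i,j$ run over the $2m$ indices $2,\dots,n-1$, and put
\[
S_1=\sum_i(K_{1i}+K_{in}),\qquad S_2=\sum_{i<j}K_{ij}.
\]
By (\ref{eq Phi}),
\[
\Phi(F,F')=(m^2+1)K_{1n}+(m-1)S_1+2S_2.
\]
Averaging (\ref{eq cycles}) over the frames $(e_1,e_n,e_i,e_j)$ gives $S_1\geq0$. Averaging it over frames taken from $e_2,\dots,e_{n-1}$ gives $S_2\geq0$. Averaging it over the frames $(e_1,e_j,e_n,e_i)$ gives
\[
K_{1n}+\frac{S_1}{2m}+\frac{S_2}{m(2m-1)}\geq0.
\]
Therefore
\[
\Phi(F,F')\geq\frac{m^2-2m-1}{2m}S_1+\frac{3m^2-2m-1}{m(2m-1)}S_2.
\]
Both coefficients are positive for $m\geq\frac52$. $\hfill\square$

\subsection{Proof of Theorem \ref{thm cone}}

We must show that $\Phi(a,h)\geq0$ whenever $h\in\Gamma$, $a\in\Gamma^*$ and $\langle a,h\rangle=0$. Such an $a$ is a nonnegative combination of generators orthogonal to $h$, so we may assume that $a$ is a generator. Then $a$ minimizes $\langle\cdot,h\rangle$ on its $O(n)$-orbit, and hence commutes with $h$. Choose a common eigenbasis in which $a$ is $P_{12}$, $E$ or $F$. The entries $h_i$ are not assumed to be ordered.

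\smallskip
\noindent\textit{Case 1: $a=P_{12}$.} This is Lemma \ref{lem plane}, and it completes setting (II).

\smallskip
\noindent\textit{Case 2: $a=E$.} Here $h_n=\sum_{i<n}h_i$. Pair $h$ with the conjugate of $F$ that has $m$ in position $i$ and $-1$ in position $n$. This gives $(m-1)h_i\geq0$ for each $i<n$. Thus $h=\sum_{i<n}h_iP_{in}$ with nonnegative coefficients. Since $E\in\Gamma$ and $\langle E,P_{in}\rangle=0$, Lemma \ref{lem plane} gives $\Phi(E,P_{in})\geq0$. Hence $\Phi(E,h)\geq0$.

\smallskip
\noindent\textit{Case 3: $a=F$.} Here $h_n=mh_1+\sum_{1<i<n}h_i$. From $\langle E,h\rangle\geq0$ we get $x:=-h_1\geq0$. From $\langle P_{1i},h\rangle\geq0$ we get $h_i\geq x$ for $1<i<n$. Since $2m=n-2$,
\[
h=xF'+\sum_{1<i<n}(h_i-x)P_{in}.
\]
We have $F\in\Gamma$ and $\langle F,P_{in}\rangle=0$ for $1<i<n$. So Lemmas \ref{lem plane} and \ref{lem F} give $\Phi(F,h)\geq0$. $\hfill\square$

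\subsection{Proof of the corollaries}

\noindent\textit{Proof of Corollary \ref{cor AC}.} The first statement follows from Theorem \ref{thm cone} and Hamilton's maximum principle \cite{Ha}. For the second, choose $\mu=c\sup|h(0)|$ so that $\mu g\pm h\in\Gamma$ at time $0$. Then $\mu(g+2t\Ric)\pm h\in\Gamma$ at all times. Apply (\ref{eq pointed}) to these two tensors and add. This gives $|h|\leq c\mu(n+2t\,\scal)$. $\hfill\square$

\medskip

\noindent\textit{Proof of Corollary \ref{cor time}.} Since $|R|\leq c\,\scal$, there are points $(x_j,t_j)$ with $t_j\to T$ and
\[
K_j:=\scal(x_j,t_j)=\max_{M\times[0,t_j]}\scal\to\infty.
\]
For a smooth symmetric two-tensor $k$, let $h$ solve (\ref{eq lich}) with $h(0)=k$, and put $L_j(k)=K_j^{-1}\tr\,h(x_j,t_j)$. By Corollary \ref{cor AC}, the $L_j$ are uniformly bounded for the $C^0$ norm and nonnegative on tensors with values in $\Gamma$. So they extend to continuous tensors with the same properties. Let $L$ be a subsequential weak-$*$ limit.

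By Section 2, $L_j(\Ric_{g_0})=1$ and $L_j(g_0)=2t_j+n/K_j$. Given a vector field $X(0)$, extend it to a solution. By (\ref{eq bochner}), $|\nabla X|^2+cK_j|X|^2$ is a subsolution of the heat equation on $[0,t_j]$. Hence
\[
L_j(\Lie_{X(0)}g_0)=2K_j^{-1}\mathrm{div}X(x_j,t_j)=O(K_j^{-1/2}).
\]
This proves the three identities.

In setting (II), identify $k$ with the function $P\mapsto\tr_Pk$ on the bundle of two-planes. These functions form a subspace that contains the constants, and $L$ is nonnegative on its nonnegative elements. By the Hahn--Banach and Riesz theorems, $L(k)=\int\tr_Pk\,\mathrm{d}V$ for a nonnegative Radon measure $V$. The first identity says that $V$ is stationary. The other two give the formula for $T$. $\hfill\square$

\medskip

\noindent\textit{Proof of Corollary \ref{cor comparison}.} The variation $k=\partial_sg_s(\cdot)$ satisfies
\[
(D_t-\Delta-2R\,\ast)k=-\Lie_Zg,\qquad Z=\mathrm{div}\,k-\tfrac12\nabla\tr\,k.
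\]
Solve $(D_t-\Delta)Y_s=Z$ with $Y_s(0)=0$. By Lemma \ref{lem commute}, $h=k+\Lie_{Y_s}g$ solves (\ref{eq lich}), so $h\in\Gamma$. Let $\varphi_s$ be the isotopy generated by $s\mapsto Y_s(t)$. Then $\partial_s\big(\varphi_s^*g_s(t)\big)=\varphi_s^*h(t)$ has nonnegative trace on every two-plane. So $\varphi_1^{-1}$ is the required map. Since $\tr\,h\geq0$, the volume of $g_s(t)$ is also nondecreasing in $s$.

Suppose that all $g_s$ are PIC1, with extinction times $T_s$. Fix $t<T_0$ and let $v=\mathrm{vol}\,g_0(t)$. The set of $s$ with $T_s>t$ is open. Suppose that it is not all of $[0,1]$, and let $\sigma$ be the first parameter outside it. By \cite{Br08} (Hamilton's theorem if $n=3$), there is $t'<T_\sigma\leq t$ with $\mathrm{vol}\,g_\sigma(t')<v$. For $s<\sigma$ close to $\sigma$ we get $\mathrm{vol}\,g_s(t)\leq\mathrm{vol}\,g_s(t')<v$, a contradiction. Hence $T_s\geq T_0$, and the same argument applies to every subpath.

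Finally let $g_1=e^{2f}g_0$ with $f\geq0$, and put $g_s=e^{2sf}g_0$. Clearly $\partial_sg_s\in\Gamma$. With $\wedge$ the Kulkarni--Nomizu product, the tensors $\hat R_s=e^{-2sf}R_{g_s}$ satisfy
\[
\hat R_s=(1-s)\hat R_0+s\hat R_1+s(1-s)\big(\tfrac12|\mathrm{d}f|^2g_0-\mathrm{d}f\otimes \mathrm{d}f\big)\wedge g_0.
\]
The last term is a nonnegative multiple of the curvature tensor of $S^{n-1}\times\mathbb{R}$. So $\hat R_s\in C$. $\hfill\square$

\section{Proof of Theorem \ref{thm main}}

Until the final paragraph of the proof, we normalize $T=1$ and consider times $t\leq\frac12$. For a solution $(g,X)$, not necessarily complete, define $h$ by (\ref{eq h}) and let
\[
u=\mathrm{dist}\big((R,h),\,C\times\Gamma\big).
\]
We write $d_t$ and $B_t$ for distances and balls of $g(t)$. Differential inequalities for nonsmooth functions are meant in the barrier sense.

\subsection{Elementary lemmas}

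We quote two known results. The first is due to Hochard \cite{Ho}; we use the form given in \cite[Proposition 4.2]{LT}. The second is due to B.-L. Chen \cite[Section 3]{BLC}.

\begin{lemma}\label{lem extension}
There are $\alpha_0\in(0,1]$ and $\Lambda_0\geq1$, depending only on $n$, with the following property. If $(V,\bar g)$ is a possibly incomplete manifold with $|R|\leq\rho^{-2}$, then there is a Ricci flow on $V\times[0,\alpha_0\rho^2]$ with $|R|\leq\Lambda_0\rho^{-2}$ whose initial metric equals $\bar g$ on $\{x:B_{\bar g}(x,\rho)\Subset V\}$.
\end{lemma}

\begin{lemma}\label{lem chen}
Consider a Ricci flow on a time interval $[0,\tau]$ for which all balls $B_t(q,\delta)$ are relatively compact. If $|R|\leq\delta^{-2}$ on $B_0(q,\delta)$ at time $0$, and $|R|\leq K/t$ on $B_t(q,\delta)$, then $|R|(q,t)\leq c(n,K)\delta^{-2}$.
\end{lemma}

\begin{lemma}\label{lem u}
Every solution satisfies
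\[
(\partial_t-\Delta)u\leq c(|R|+|h|)u\qquad\text{and}\qquad |R|\leq c(1+|\nabla X|+u).
\]
\end{lemma}

\noindent\textit{Proof.} Write $S=(R,h)$ and $\mathcal{F}(S)=(Q(R),2R\ast h)$. At a given point, let $\bar S=(\bar R,\bar h)$ be the nearest point of $C\times\Gamma$. Then $|\bar S|\leq|S|$.

If $u=0$ at the point, the zero function is a lower barrier. Otherwise let $\nu=(S-\bar S)/u$, and extend $\nu$ by parallel transport along radial geodesics and by $D_t$-parallel transport in time. Then $\langle\nu,S\rangle\leq u$, with equality at the point. Theorem \ref{thm cone} gives $\langle\nu,\mathcal{F}(\bar S)\rangle\leq0$. So at the point
\[
(\partial_t-\Delta)\langle\nu,S\rangle\leq\langle\nu,\mathcal{F}(S)-\mathcal{F}(\bar S)\rangle\leq c|S|u.
\]

For the second inequality, $|\bar R|\leq c\,\scal(\bar R)$ gives $|R|\leq c\max\{\scal,0\}+cu$. Also $\tr\,\bar h\geq0$ gives $2(1-t)\scal\leq n+2\,\mathrm{div}X+cu$. $\hfill\square$

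\medskip

Put $\Lambda=8\Lambda_0$, and fix $\alpha\in(0,\alpha_0]$ with $e^{n\Lambda\alpha}\leq\frac54$.

\begin{definition}
Let $b\geq1$ and $\rho>0$. A ball $B_t(q,D)$ is $(b,\rho)$-\emph{good} if it is relatively compact in the domain of the solution at time $t$, and on it we have
\[
|R|\leq\rho^{-2},\qquad|\nabla X|\leq\rho^{-2},\qquad \rho^2u+\Big(\frac{|X|}{b}-1\Big)_+\leq\exp\frac{d_t(q,\cdot)-D}{\rho}.
\]
\end{definition}

On a good ball $|X|\leq2b$. A smaller concentric ball is also good.

\begin{lemma}\label{lem step}
There are $\varepsilon\in(0,1)$ and $N\geq1$, depending only on $n$, with the following property. Let $b\geq1$, $\rho\leq\varepsilon/b$ and $\alpha\rho^2\leq s'-s\leq\rho^2$. Let $(g,X)$ be a solution on $U\times[s,s']$ with $|R|\leq\Lambda\rho^{-2}$ and $|X|\leq4b$. Suppose that $B_s(q,D)$ is $(b,\rho)$-good, where $D>N\rho$. Then:
\begin{enumerate}
\item $B_t(q,D-N\rho)\subset B_s(q,D-\rho)$ for all $t\in[s,s']$;
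\item $B_{s'}(q,D-N\rho)$ is $(b,\rho')$-good for every $\rho'\in[\rho,\sqrt2\rho]$.
\end{enumerate}
\end{lemma}

\noindent\textit{Proof.} The constants $c$ below do not depend on $\varepsilon$ or $N$. Note that $\rho\leq b\rho\leq\varepsilon<1$.

Let $G=(128b^2+|X|^2)|\nabla X|^2$. By (\ref{eq bochner}) and the inequality
\[
8|X||\nabla X|^2|\nabla^2X|\leq|\nabla X|^4+16|X|^2|\nabla^2X|^2,
\]
we have $(\partial_t-\Delta)G\leq-c^{-1}b^{-4}G^2+cb^4\rho^{-4}$. As in Shi's local derivative estimate, apply the maximum principle to $\eta G$ and to $(t-s)\eta G$, where $\eta$ is a distance cutoff at scale $\rho$. On $B_s(q,D-\rho)$ this gives
\begin{equation}\label{eq gradient}
|\nabla X|\leq c(\rho^{-2}+b\rho^{-1})\leq c\rho^{-2}\ \text{ on }[s,s'],\qquad|\nabla X|\leq cb\rho^{-1}\leq c\varepsilon\rho^{-2}\ \text{ at time }s'.
\end{equation}
Hence $|R|+|h|\leq c\rho^{-2}$ on $B_s(q,D-\rho)\times[s,s']$. By Lemma \ref{lem u}, the function $w=\rho^2u+(|X|/b-1)_+$ satisfies
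\[
w\leq c,\qquad(\partial_t-\Delta)w\leq c\rho^{-2}w
\]
on this set.

Write $d=d_t(q,\cdot)$. The Hamilton--Perelman distance estimate gives $\partial_td\geq-c/\rho$; see \cite[Lemma 8.3]{Pe}, and \cite[Section 3]{ST22} for the local form. So there is $c_1=c_1(n)$ such that $B_t(q,D-c_1\rho)\subset B_s(q,D-2\rho)$ for all $t\in[s,s']$. Taking $N\geq c_1$ proves the first assertion.

Together with the Laplacian comparison theorem, the same estimate gives
\[
(\partial_t-\Delta)\cosh(d/\rho)\geq-c\rho^{-2}\cosh(d/\rho)
\]
on the compact region $\{d\leq D-c_1\rho\}$. On the parabolic boundary of this region we have $w\leq c\,e^{-D/\rho}\cosh(d/\rho)$. At $t=s$ this holds because the ball is good, and on the lateral boundary it holds because $w\leq c$. Since $s'-s\leq\rho^2$, the maximum principle gives $w\leq c\,e^{(d-D)/\rho}$ on the whole region.

Put $D'=D-N\rho$. At time $s'$ we obtain $w\leq c\,e^{-N}e^{(d-D')/\rho}$ on $B_{s'}(q,D')$. By Lemma \ref{lem u} and (\ref{eq gradient}), on this ball
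\[
|R|+|\nabla X|\leq c(\varepsilon+e^{-N})\rho^{-2}.
\]
Choose $\varepsilon$ small and $N$ large, so that $w\leq\frac12e^{(d-D')/\rho}$ and $|R|+|\nabla X|\leq\frac12\rho^{-2}$. The second assertion follows. $\hfill\square$

\subsection{Construction of the flow}

\begin{proposition}\label{prop short}
There is $c_0=c_0(n)\in(0,\frac12]$ with the following property. Under the assumptions of Theorem \ref{thm main}, with $T=1$ and $A\geq1$, there is a complete solution $(g,X)$ on $M\times[0,\tau]$, $\tau=c_0/A$, with initial value $(g_0,X_0)$ and with $u\equiv0$. It satisfies $|X|\leq A\,d_t(p,\cdot)+A_1$ for some constant $A_1$.
\end{proposition}

\noindent\textit{Proof.} We may assume $A_0\geq0$. For $r\geq1$ put
\[
b_r=2Ar,\qquad\rho_r(t)=\min\{\sqrt t,\ \varepsilon/b_r\}.
\]
An \emph{$r$-partition} of $[0,t]$ is a sequence $0<t_0<\dots<t_l=t$ with $t_{k+1}=t_k+\alpha\rho_k^2$, where $\rho_k=\rho_r(t_k)$. Iterating backwards from $t$ shows that there are such partitions with $t_0$ arbitrarily small. We have $\rho_k\leq\rho_{k+1}\leq\sqrt2\rho_k$.

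The $\rho_k$ increase geometrically until they reach $\varepsilon/b_r$, and then stay constant. Hence $\sum_k\rho_k\leq c(1+b_rt)$. So we can fix $c_0$ and $r_0\geq1$, depending only on $n$, such that for $r\geq r_0$ and $t\leq\tau$,
\[
D_k:=r-(N+3)\Big(\rho_0+\sum_{i<k}\rho_i\Big)\geq\frac{3r}{4}\qquad(0\leq k\leq l).
\]
For $q\in M$ put $r_q=r_0+A_0+d_0(p,q)$. If $r\geq r_q$, then $|X_0|\leq b_r$ on $B_0(q,r)$ and $|X_0|\leq\frac32b_r$ on $B_0(q,r+1)$.

Consider a solution on an open subset of $M\times[0,\tau]$, with initial value $(g_0,X_0)$. We say that it has property $\mathcal{P}(q,r)$ if each ball $B_t(q,3r/4)$, $0\leq t\leq\tau$, is relatively compact in the domain at time $t$, and if for $t>0$ we have on this ball
\[
|R|\leq2\Lambda_0\rho_r(t)^{-2},\qquad|X|\leq2b_r.
\]

\smallskip
\noindent\textit{Step 1. Let $\Omega$ be a closed $g_0$-ball, and let $r\geq r_q$ for all $q\in\Omega$. Then there is a solution with property $\mathcal{P}(q,r)$ for all $q\in\Omega$.}

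The initial data are smooth on compact sets. So Lemma \ref{lem extension}, together with a Dirichlet problem for $X$, gives a solution for a short time on a neighborhood of the closure of $\bigcup_{q\in\Omega}B_0(q,r+1)$. Choose an $r$-partition of $[0,\tau]$ with $t_0$ so small that $\rho_0=\sqrt{t_0}$, and that on this union
\[
|R|\leq\rho_0^{-2},\qquad|\nabla X|\leq\rho_0^{-2},\qquad|X|\leq2b_r\qquad\text{for }t\leq t_0.
\]
At time $0$ we have $u=0$, so $B_0(q,r)$ is $(b_r,\rho_0)$-good. By Lemma \ref{lem step}, so is $B_{t_0}(q,D_0)$.

Suppose that $B_{t_k}(q,D_k)$ is $(b_r,\rho_k)$-good for all $q\in\Omega$, where $k<l$. Put
\[
V_i=\bigcup_{q\in\Omega}B_{t_k}(q,D_k-i\rho_k),\qquad i=0,1,2.
\]
Lemma \ref{lem extension}, applied to $V_0$, continues the flow to $V_1\times[t_k,t_{k+1}]$ with $|R|\leq\Lambda_0\rho_k^{-2}$. To continue $X$, choose a smooth domain between $\overline{V_2}$ and $V_1$, and solve $(D_t-\Delta)X=0$ on it with zero boundary values. As initial value take $\chi X(t_k)$, where $0\leq\chi\leq1$ is a cutoff equal to $1$ on $V_2$. The maximum principle gives $|X|\leq2b_r$.

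We keep the new solution on $V_2\times[t_k,t_{k+1}]$. It joins the old one smoothly, because the equations determine all time derivatives at $t_k$. Apply Lemma \ref{lem step} with $U=V_2$ and $D=D_k-3\rho_k$. It shows that $B_{t_{k+1}}(q,D_{k+1})$ is $(b_r,\rho_{k+1})$-good, and that $B_t(q,3r/4)\Subset V_2$ for $t\in[t_k,t_{k+1}]$. Since $\rho_k^{-2}\leq2\rho_r(t)^{-2}$ on this interval, induction on $k$ proves Step 1.

\smallskip
\noindent\textit{Step 2. Suppose that a solution has property $\mathcal{P}(q,2r)$, where $r\geq r_q$. Then for every $t\in(0,\tau]$ the ball $B_t(q,3r/4)$ is $(b_r,\rho_r(t))$-good and contained in $B_0(q,r)$. In particular, $\mathcal{P}(q,r)$ holds.}

Take an $r$-partition of $[0,t]$ with $t_0$ small. As in Step 1, $B_{t_0}(q,D_0)$ is $(b_r,\rho_0)$-good and contained in $B_0(q,r)$. We have $\rho_{2r}\geq\frac12\rho_r$ and $b_{2r}=2b_r$. So for $s\in[t_k,t_{k+1}]$, property $\mathcal{P}(q,2r)$ gives
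\[
|R|\leq\Lambda\rho_k^{-2},\qquad|X|\leq4b_r\qquad\text{on }B_s(q,3r/2).
\]
Under this curvature bound, lengths grow by a factor of at most $e^{n\Lambda\alpha}\leq\frac54$ during $[t_k,t_{k+1}]$. By continuity, $U=B_{t_k}(q,\frac{11}{10}r)$ stays inside $B_s(q,\frac{11}{8}r)$ throughout the interval. So Lemma \ref{lem step} applies on $U\times[t_k,t_{k+1}]$. By induction, $B_{t_{k+1}}(q,D_{k+1})$ is $(b_r,\rho_{k+1})$-good and contained in $B_{t_k}(q,D_k)$. This proves Step 2.

\smallskip
\noindent\textit{Step 3. Passing to the limit.}

For large $j$, let $(g_j,X_j)$ be given by Step 1 with $\Omega=\overline{B_0(p,j)}$ and $r=2^j$. By downward induction, the conclusion of Step 2 holds for each $q\in\Omega$ and each power $r$ of $2$ with $r_q\leq r\leq2^{j-1}$.

The smallest such $r$ is at most $2r_q$. On the corresponding ball $B_t(q,3r/4)$ we get the following bounds, which do not depend on $j$:
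\begin{equation}\label{eq uniform}
|R|\leq\max\big\{t^{-1},(4Ar_q/\varepsilon)^2\big\},\qquad|X_j|\leq8Ar_q.
\end{equation}
The largest such $r$ is $2^{j-1}$. With $\rho=\rho_r(t)$ it gives
\begin{equation}\label{eq small}
u(q,t)\leq\rho^{-2}e^{-3r/(4\rho)}\leq cr^{-2}\to0\qquad\text{as }j\to\infty.
\end{equation}

By (\ref{eq uniform}) and Lemma \ref{lem chen}, the curvature of $g_j$ is bounded on compact subsets of $M\times[0,\tau]$, uniformly in $j$. All $g_j$ have the same smooth initial value. So Shi's local estimates bound all derivatives up to $t=0$, and linear parabolic estimates do the same for $X_j$. A subsequence converges locally smoothly to a solution $(g,X)$ on $M\times[0,\tau]$. By (\ref{eq small}), it has $u\equiv0$.

The inclusions $B_t(p,3r/4)\subset B_0(p,r)$ pass to the limit for all large powers $r$ of $2$. Hence $g(t)$ is complete, and $d_0(p,\cdot)\leq3d_t(p,\cdot)+2r_p$.

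\smallskip
\noindent\textit{Step 4. The growth rate of $X$ is preserved.}

Write $d=d_t(p,\cdot)$. By (\ref{eq uniform}) and the last inequality, $|X|$ grows at most linearly in $d$. The curvature is bounded on the compact set $\{d\leq1\}$. So by \cite[Lemma 8.3(a)]{Pe} there is a constant $\beta\geq0$ with $(\partial_t-\Delta)d\geq-\beta$ on $\{d>1\}$.

Choose $A'\geq A_0$ with $|X|\leq A'$ on $\{d\leq1\}$. For $\delta>0$, the function
\[
A(d+\beta t)+A'+\delta e^{d+(\beta+2)t}
\]
is a strict supersolution of the heat equation on $\{d>1\}$. It exceeds $|X|$ at $t=0$, on $\{d\leq1\}$, and outside a compact set. By the maximum principle it exceeds $|X|$ everywhere. Letting $\delta\to0$ gives $|X|\leq Ad+A_1$. $\hfill\square$

\medskip

\noindent\textit{Proof of Theorem \ref{thm main}.} We may assume $A\geq1$. Replacing $(g_0,T)$ by $(\lambda g_0,\lambda T)$, with the same vector field, changes neither condition (\ref{eq criterion}) nor the constant $A$. So Proposition \ref{prop short} gives a complete flow with curvature in $C$ on $[0,\tau T]$, where $\tau=c_0/A$.

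At time $\tau T$ the hypotheses of the theorem hold again, with the same $A$ and with $T$ replaced by $(1-\tau)T$. After $k$ repetitions the flow is defined on $[0,T-(1-\tau)^kT]$, and the pieces join smoothly. Letting $k\to\infty$ completes the proof. $\hfill\square$

\end{document}
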